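\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Stab{\mathrm{Stab}}
\newcommand\ren{\mathrm{ren}}
\newcommand\om{\omega}
\newcommand\g{\gamma}
\newcommand\eps{\epsilon}
\newcommand\de{\delta}
\newcommand\si{\sigma}
\newcommand\Si{\Sigma}
\newcommand\La{\Lambda}
\newcommand\oo{\infty}
\newcommand\es{\varnothing}
\newcommand\hdi{$\sH$-difference-invariant}

\title[Height functions and speed]{Height functions and the speed\\ of self-avoiding walks}
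\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Self-avoiding walk on a graph is called sub-ballistic if a uniformly chosen
$n$-step walk is exponentially unlikely to reach a distance of order $n$.
Duminil-Copin and Hammond proved this property for the hypercubic lattice,
using its reflections and rotations. It is proved here for every
quasi-transitive graph of polynomial growth with degree at least three.
These graphs include all crystal lattices in three or more dimensions, and
all Cayley graphs of infinite nilpotent groups that are not virtually
$\ZZ$ or $\ZZ^2$.

The result follows from a theorem about the height functions of Grimmett and
Li. On any quasi-transitive graph with at least cubic growth, every unimodular
height function has zero speed along the self-avoiding walk, and the number of
$n$-step bridges is $o(\mu^n)$, where $\mu$ is the connective constant.
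The theorem also yields graphs of exponential growth with sub-ballistic
self-avoiding walk, among them all Cayley graphs of the lamplighter group.
\end{abstract}

\maketitle

\section{Introduction, and summary of results}

This article is concerned with the distance travelled by a long self-avoiding
walk (SAW) on a quasi-transitive graph. The basic question is the following:
if a walk is chosen uniformly from the $n$-step SAWs with a given starting
point, does it reach a distance of order $n$? Self-avoidance pushes a walk
away from its past, and the answer is positive for one-dimensional lattices
\cite{AJ}, for many hyperbolic tilings \cite{MW}, for non-amenable graphs of
large girth \cite{NP}, and for graphs with a transitive, non-unimodular group of
automorphisms \cite{Hut}.

Negative answers have been harder to obtain. Duminil-Copin and Hammond
\cite{DH} proved that SAW on $\ZZ^D$ is sub-ballistic when $D\ge2$.
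Quantitative versions have since been found for the hexagonal lattice \cite{KP}
and for $\ZZ^D$ \cite{APPP}. These proofs rely on the symmetries of
the lattice. In \cite{DH}, pieces of a walk are reflected in a
hyperplane and rotated through a right angle. Neither operation is available on a
general crystal lattice, or on a general Cayley graph.

Grimmett and Li \cite{GL-loc,GL-Cay} introduced \emph{graph height functions}
in order to extend the bridge theory of Hammersley and Welsh \cite{HW} to graphs
without such symmetries. They proved that the bridges of a unimodular
height function have the same exponential growth rate $\mu$ as SAWs,
and they constructed such functions on many Cayley graphs. The same framework has
been used recently to count polygons \cite{Gri}. This theory does not say how high a
long walk climbs. Reversal of time does not settle the matter either, since it is
compatible with half of the walks climbing at a positive speed while the
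other half descend. That is what happens on $\ZZ$.

Our principal result, Theorem \ref{thm:main}, excludes this behaviour on all
graphs of at least cubic growth. If $h$ is a unimodular height function
on such a graph, and $\om$ is a uniform $n$-step SAW, then for every $\eps>0$,
\[
\max_{i\le n}|h(\om_i)-h(\om_0)|<\eps n
\]
except on an event of exponentially small probability. Three consequences follow.
\begin{enumerate}
\item SAW is sub-ballistic on every quasi-transitive graph of polynomial growth
with degree $D\ge3$ (Theorem \ref{thm:poly}).
\item SAW is sub-ballistic on every Cayley graph of a lamplighter group or a solvable
Baumslag--Solitar group (Theorem \ref{thm:exp}). We know of no earlier
example with exponential growth.
\item The number of $n$-step bridges is $o(\mu^n)$ (Theorem \ref{thm:bridge}).
\end{enumerate}

The proof follows the two-part scheme of \cite{DH}, which is based on Kesten's
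measure on irreducible bridges \cite{Kes}: positive speed forces this
measure to have finite mean, and finite mean is impossible. Both parts require
different arguments here. In the first, renewals are created by inserting short
ascending paths and translating the rest of the walk. In the second, an
ascending, a descending, and another ascending bridge are joined in the shape of the letter N.
Random walk estimates show that the three avoid one another often enough to
produce more bridges than can exist.

Two natural cases are left open. One is quadratic growth, where our intersection
estimate fails, so that the planar results of \cite{DH,KP} are not recovered.
The other is that of graphs with no height function, such as the standard Cayley graph of the
Grigorchuk group. We obtain no rate for the convergence of the speed to zero.

Here is the plan of the paper. Section \ref{sec:not} contains notation and
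background. The theorems on height functions are stated in Section
\ref{sec:speed}, and are applied to graph-distance in Section \ref{sec:sub}.
They are reduced in Section \ref{sec:irr} to two propositions, whose
proofs occupy Sections \ref{sec:pf1}--\ref{sec:pf2}.

\section{Graphs, walks, and growth}\label{sec:not}

Let $\sG$ be the set of infinite, connected, locally finite, simple graphs
$G=(V,E)$ that are quasi-transitive, meaning that $\Aut(G)$ has finitely many
orbits on $V$. Graph-distance is denoted $d_G$, and $B_r$ is the ball of radius
$r$ about a fixed vertex. We say that $G$ has \emph{at least cubic growth} if
$|B_r|\ge cr^3$ for some $c>0$ and all $r$. Constants $c$, $C$ are positive and
finite, and may change from line to line.

A walk $\om=(\om_0,\dots,\om_n)$ has length $|\om|=n$. We write $\om[i,j]$ for a
sub-walk and $\om^{-1}$ for the reversed walk, and concatenation is denoted by
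juxtaposition. Erasing the loops of a walk produces a SAW with the same endpoints,
which is no longer than the original and uses no new vertex.

Let $\Si_n(v)$ be the set of $n$-step SAWs from $v$, let $\PP^v_n$ be the uniform
measure on it, and let $\si_n=\max_v|\Si_n(v)|$. By Hammersley's theorem \cite{Ham},
there is a \emph{connective constant} $\mu\ge1$ such that
$|\Si_n(v)|^{1/n}\to\mu$ for every $v$. The \emph{weight} of a walk is
\[
W(\om)=\mu^{-|\om|},
\]
and the weight of a set of walks is the sum of the weights of its members.

A subgroup $\sH\le\Aut(G)$ is \emph{unimodular} if $|\Stab_uv|=|\Stab_vu|$
whenever $u$, $v$ lie in the same orbit, where $\Stab_u$ is the stabilizer of $u$
in $\sH$. A group acting on its own Cayley graph is unimodular. If $\sH$ is unimodular,
and $O=\sH o$ is an orbit, the \emph{mass-transport principle}
\cite[Sect.\ 8.2]{LP} states that
\begin{equation}\label{eq:mtp}
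\sum_{v\in O}F(o,v)=\sum_{v\in O}F(v,o)
\end{equation}
for every $F:O\times O\to[0,\oo]$ that is invariant under the diagonal action of $\sH$.

The following summarizes results of Gromov \cite{Gro}, Trofimov \cite{Trof}, and
Losert \cite{Los}. See also \cite[Sects 5, 12]{Woe}.

\begin{theorem}\label{thm:struct}
Let $G\in\sG$, and suppose that, for some $k$, we have $|B_r|\le r^k$ for infinitely many $r$.
\begin{enumerate}
\item[(a)] There is an integer $D\ge1$ such that $cr^D\le|B_r|\le Cr^D$ for $r\ge1$.
\item[(b)] Every quasi-transitive subgroup of $\Aut(G)$ is unimodular.
\item[(c)] Every quasi-transitive subgroup has a finite-index subgroup $\sH$ that admits a
homomorphism $\rho$ onto a finitely generated, torsion-free, nilpotent group $\La$,
together with a quasi-isometry $\psi:V\to\La$ satisfying
$\psi(\g v)=\rho(\g)\psi(v)$ for $\g\in\sH$ and $v\in V$. If $D=3$, then $\La=\ZZ^3$.
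\end{enumerate}
\end{theorem}

Part (c) is usually stated as follows: $\Aut(G)$ has a normal subgroup with finite orbits, and
induces on the set of these orbits a finitely generated, virtually nilpotent group with finite stabilizers.
A torsion-free nilpotent subgroup of finite index then acts freely on this set, and $\psi$ is
obtained by choosing orbit representatives.

In the situation of Theorem \ref{thm:struct}, $G$ is said to have \emph{polynomial growth with degree $D$}.
By part (a), a graph with at least cubic growth either has polynomial growth with degree $3$, or satisfies
$|B_r|\ge cr^4$. We call these the \emph{cubic case} and the \emph{quartic case}.

\section{The speed of a height function}\label{sec:speed}

Let $G\in\sG$, and let $\sH\le\Aut(G)$ act quasi-transitively. Following \cite{GL-Cay}, a function
$h:V\to\ZZ$ is called \emph{\hdi} if
\[
h(\g u)-h(\g v)=h(u)-h(v),\qquad u,v\in V,\ \g\in\sH.
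\]
The pair $(h,\sH)$ is a \emph{graph height function} if, in addition, $h$ vanishes at a chosen origin,
and every vertex has both a strictly higher and a strictly lower neighbour. It is called \emph{unimodular} if $\sH$ is
unimodular. The conditions on the origin and the neighbours are not needed in our main theorem.

\begin{theorem}[Zero speed]\label{thm:main}
Let $G\in\sG$ have at least cubic growth, let $\sH\le\Aut(G)$ be quasi-transitive and unimodular,
and let $h:V\to\ZZ$ be \hdi. For $\eps>0$, there exists $c>0$ such that
\[
\PP_n^v\Bigl(\max_{i\le n}|h(\om_i)-h(\om_0)|\ge\eps n\Bigr)\le e^{-cn}
\]
for all $v\in V$ and all large $n$.
\end{theorem}

The graph $\ZZ$ shows that some growth condition is required. Unimodularity is required also.
Indeed, let $G$ be the $3$-regular tree, $\sH$ the stabilizer of an end, and $h$ the Busemann
function of that end. A uniform SAW takes a tight number of steps towards the end, and all
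its other steps away from it.

Let $b_n(v)$ be the number of $\om\in\Si_n(v)$ with $h(\om_0)<h(\om_i)\le h(\om_n)$ for $1\le i\le n$.
These are the bridges of \cite{GL-loc}, where it is proved that they have exponential growth rate
$\mu$ when $(h,\sH)$ is a unimodular graph height function.

\begin{theorem}[Bridges]\label{thm:bridge}
Let $G\in\sG$ have at least cubic growth, and let $(h,\sH)$ be a unimodular graph height function. Then
$b_n(v)/\mu^n\to0$ as $n\to\oo$, for every $v\in V$.
\end{theorem}

The two theorems are proved in Section \ref{sec:irr}.

\section{Graphs with sub-ballistic walks}\label{sec:sub}

We say that SAW on $G$ is \emph{sub-ballistic} if, for $\eps>0$, there exists $c>0$ such that
\[
\PP_n^v\Bigl(\max_{i\le n}d_G(\om_0,\om_i)\ge\eps n\Bigr)\le e^{-cn}
\]
for all $v$ and all large $n$. Theorem \ref{thm:main} implies this property whenever a walk cannot
travel far without a large change in some height function. The proofs of the next two theorems
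are given after the examples.

\begin{theorem}\label{thm:poly}
Self-avoiding walk is sub-ballistic on every $G\in\sG$ having polynomial growth with degree $D\ge3$.
\end{theorem}

\begin{theorem}\label{thm:exp}
Self-avoiding walk is sub-ballistic on every locally finite Cayley graph of the following groups:
\begin{enumerate}
\item[(a)] the lamplighter group $F\wr\ZZ$, where $F$ is finite and non-trivial,
\item[(b)] the Baumslag--Solitar group $\langle a,t\mid tat^{-1}=a^m\rangle$, where $m\ge2$.
\end{enumerate}
\end{theorem}

\begin{example}
Theorem \ref{thm:poly} applies to every connected, locally finite graph on which $\ZZ^D$, $D\ge3$,
acts freely with finitely many orbits. No other symmetry is needed. It applies also to every
Cayley graph of the discrete Heisenberg group.
\end{example}

\begin{example}
Consider the Diestel--Leader graph $\mathrm{DL}(p,q)$ with $p,q\ge2$. If $p\ne q$, its automorphism group is transitive and
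non-unimodular, so SAW is ballistic by \cite{Hut}. If $p=q$, it is a Cayley graph of
$(\ZZ/q\ZZ)\wr\ZZ$, so SAW is sub-ballistic. Thus SAW on $\mathrm{DL}(p,q)$ is ballistic if and only if $p\ne q$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Take $\sH$, $\La$, $\psi$ as in Theorem \ref{thm:struct}(c), and let $s$ be the nilpotency class of $\La$.
Embed $\La$ in its Mal'cev completion, with Lie algebra $\mathfrak n$. Write
$\log g=x_1(g)+\dots+x_s(g)$, where $x_j(g)$ lies in a fixed complement of the $(j+1)$th term of
the lower central series of $\mathfrak n$ in the $j$th. The word length satisfies
\begin{equation}\label{eq:box}
|g|\le C\Bigl(1+\max_j\|x_j(g)\|^{1/j}\Bigr),
\end{equation}
see \cite{Gui}.

For every homomorphism $\chi:\La\to\ZZ$, the function $\chi\circ\psi$ is \hdi. The coordinates of $x_1$ are linear
combinations of finitely many such $\chi$. Let $\de\in(0,1)$ and $g_i=\psi(\om_0)^{-1}\psi(\om_i)$.
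By Theorem \ref{thm:main}, we have $\max_i\|x_1(g_i)\|\le\de n$ except on an event of exponentially small probability.

The elements $g_i^{-1}g_{i+1}$ lie in a fixed finite set. By the Baker--Campbell--Hausdorff formula,
$x_j(g_{i+1})-x_j(g_i)$ is a polynomial in the coordinates of $g_i$ with bounded coefficients. Its
degree is at most $j-1$ when the coordinates of $x_k$ are given degree $k$. It follows by induction on $j$ that
\[
\max_i\|x_j(g_i)\|\le C\de n^j,\qquad n\ge1/\de,
\]
where $C$ does not depend on $\de$. By \eqref{eq:box}, $\max_id_G(\om_0,\om_i)\le C(1+\de^{1/s}n)$, and $\de$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Both groups have exponential growth and a natural homomorphism $h$ onto $\ZZ$, to which Theorem \ref{thm:main}
applies. Consider an $n$-step walk from the identity on which $|h|\le r$, and let $g$ be one of its vertices.

In case (a), the lamp configuration of $g$ is supported in an interval of length $2r+C$, whence $|g|\le C(r+1)$.
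In case (b), $g$ is an affine map $x\mapsto m^kx+y$ with $|k|\le r$, $y\in m^{-r-C}\ZZ$, and $|y|\le Cnm^r$.
On expanding $y$ in base $m$, we obtain $|g|\le C(r+1+\log n)$. Now take $r=\de n$ with $\de$ small.
\end{proof}

\section{Irreducible bridges}\label{sec:irr}

Let $G$, $\sH$, $h$ be as in Theorem \ref{thm:main}. We may assume that $h$ is unbounded. In the cubic case we replace
$\sH$ by the finite-index subgroup of Theorem \ref{thm:struct}(c), which is again unimodular.
We shall also assume the following.
\begin{enumerate}
\item[(A)] There is an orbit $O=\sH o$, and a non-trivial walk from $o$ to a vertex of $O$ along which $h$ is
strictly increasing.
\end{enumerate}
The images of this walk under $\sH$ are called \emph{ascents}. Every vertex of $O$ is the start of some ascent, and the end of some ascent.

Condition (A) holds for a graph height function, since an increasing ray must visit some orbit twice. In general it may be
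arranged as follows. Let $(v_0,\dots,v_l)$ be a shortest walk whose ends lie in the same orbit and satisfy
$\Delta:=h(v_l)-h(v_0)>0$. The vertices $v_0,\dots,v_{l-1}$ lie in distinct orbits. Otherwise some shorter sub-walk has its ends in the same orbit,
and either it gains height, or it can be cut out (translating the remainder) without reducing $\Delta$.
We may therefore choose $\phi:V\to\ZZ$, constant on orbits, such that $lh+\phi$ takes the value $i\Delta$ at $v_i$ for $0\le i\le l$.
Since $\phi$ is bounded, it suffices to prove Theorem \ref{thm:main} for $lh+\phi$.

Let $d=\max\{|h(u)-h(v)|:u\sim v\}$, and let $R\ge1$ be such that every vertex is within distance $R$ of $O$.

From now on, a \emph{bridge} is a SAW $\pi$ of length $n\ge1$ with $\pi_0,\pi_n\in O$, such that $\pi_0$ is its unique lowest
vertex and $\pi_n$ is its unique highest vertex. A \emph{renewal} of an $n$-step SAW $\om$ is an index $0<i<n$ such that
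\[
\om_i\in O,\qquad h(\om_j)<h(\om_i)<h(\om_k)\quad\text{whenever }j<i<k.
\]
The number of renewals is denoted $\ren(\om)$. A bridge with no renewal is \emph{irreducible}. A concatenation of bridges is a
bridge, and every bridge is a concatenation of irreducible bridges in exactly one way.

Let $I(z)=\sum_\pi z^{|\pi|}$, the sum being over irreducible bridges from $o$. For $z<1/\mu$ we have
$\sum_kI(z)^k\le\sum_n\si_nz^n<\oo$, and hence $I(1/\mu)\le1$. The argument turns on the condition
\begin{equation}\label{eq:F}
\sum_\pi W(\pi)=1,\qquad \ell:=\sum_\pi|\pi|\,W(\pi)<\oo,
\end{equation}
where the sums are again over irreducible bridges from $o$.

\begin{proposition}\label{prop:1}
If \eqref{eq:F} fails, then for $v\in V$ and $\eps>0$,
\begin{equation}\label{eq:up}
\limsup_{n\to\oo}\bigl|\{\om\in\Si_n(v):h(\om_n)-h(\om_0)\ge\eps n\}\bigr|^{1/n}<\mu.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:2}
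Condition \eqref{eq:F} fails.
\end{proposition}

Unimodularity and the growth condition are used only for the second proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the two propositions, \eqref{eq:up} holds for $h$, and likewise for $-h$. If $|h(\om_i)-h(\om_0)|\ge\eps n$, then
$i\ge\eps n/d$. We cut the walk at $i$, apply \eqref{eq:up} to the first part, and count the second part by
$\si_{n-i}\le\mu^{n-i}e^{o(n)}$. Summing over $i$ shows that the number of such walks is at most
$\mu^ne^{-2cn}$ for some $c>0$ and all large $n$. The claim follows since $|\Si_n(v)|=\mu^ne^{o(n)}$ and there are finitely many orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}]
Here (A) holds without altering $h$. Let $u_n$ be the weight of the set of $n$-step bridges from $o$. This is a renewal sequence, and by
Proposition \ref{prop:2} its inter-arrival law is either defective or of infinite mean. Therefore $u_n\to0$.

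From any vertex $w$, take $Rd+1$ strictly upward steps, then at most $R$ steps to $O$, then $Rd+1$ ascents, and erase loops.
The result is a SAW of bounded length from $w$ to $O$, with $w$ as its unique lowest vertex and its other end as its unique highest.
There is a similar SAW from $O$ up to $w$. Attaching such walks to the two ends of a walk counted by $b_n(v)$ gives a
bridge from a fixed vertex of $O$. Hence $b_n(v)\mu^{-n}\le C\sum_{0\le k\le C}u_{n+k}\to0$.
\end{proof}

\section{Proof of Proposition \ref{prop:1}}\label{sec:pf1}

Assume that \eqref{eq:F} fails. We show in turn that renewals are rare, that certain approximate renewals are rare, and that
positive speed would make the latter common.

\begin{lemma}\label{lem:ren}
Let $A>0$. For all sufficiently small $\eta>0$, there exists $C$ such that
\[
\sum_{\om\in\Si_n(v)}W(\om)(1+A\eta)^{\ren(\om)}\le Ce^{\eta n},\qquad v\in V,\ n\ge0.
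\]
\end{lemma}

\begin{proof}
Let $z=e^{-\eta}/\mu$. Since \eqref{eq:F} fails, $(1-I(z))/\eta\to\oo$ as $\eta\downarrow0$. Thus $(1+A\eta)I(z)<1$ for small $\eta$.
A SAW with $k\ge1$ renewals consists of a SAW, followed by $k-1$ irreducible bridges, followed by a SAW. With $\chi=\sum_n\si_nz^n<\oo$, we obtain
\[
\sum_n\sum_{\om\in\Si_n(v)}z^n(1+A\eta)^{\ren(\om)}\le\chi+\frac{\chi^2(1+A\eta)}{1-(1+A\eta)I(z)}<\oo.\qedhere
\]
\end{proof}

Let $K\ge1$. A time $i\in[K,n-K]$ is called \emph{$K$-good} for an $n$-step walk $\om$ if
\begin{align*}
h(\om_j)&<h(\om_i)-Rd&&\text{for }0\le j\le i-K,\\
h(\om_j)&>h(\om_i)+Rd&&\text{for }i+K\le j\le n.
\end{align*}
Let $N_K(\om)$ be the number of $K$-good times.

\begin{lemma}\label{lem:good}
For $K\ge1$ and $\eps>0$, there exist $t>0$ and $C$ such that
\[
\sum_{\om\in\Si_n(v)}W(\om)e^{tN_K(\om)}\le Ce^{\eps tn},\qquad v\in V,\ n\ge0.
\]
\end{lemma}

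\begin{proof}
Let $m=(K+2R)d+1$. For each vertex $u$ we fix a walk $\alpha_u$, of length at most $R$, from $u$ to some $u'\in O$.
We fix also a walk $\lambda_u$ from $u'$ made of $2m$ ascents, and an element $\g_u\in\sH$ that maps $u'$ to the last vertex of $\lambda_u$.
The \emph{midpoint} of $\lambda_u$ is the end of its $m$th ascent.

Let $\om\in\Si_n(v)$, and let $i_1<\dots<i_k$ be $K$-good times with gaps at least $2K$. Write $u_j=\om_{i_j}$.
For $j=k,k-1,\dots,1$ in turn, we insert the walk
\[
\alpha_{u_j}\,\lambda_{u_j}\,(\g_{u_j}\alpha_{u_j})^{-1}
\]
at time $i_j$, and apply $\g_{u_j}$ to everything that follows the insertion.

The portion of the new walk between the $j$th and $(j+1)$th midpoints is an image under $\sH$ of a walk
$\beta\,\om[i_j,i_{j+1}]\,\beta'$. Here $\beta$ is the second half of $\g_{u_j}^{-1}\lambda_{u_j}$ followed by $\alpha_{u_j}^{-1}$,
and $\beta'$ is $\alpha_{u_{j+1}}$ followed by the first half of $\lambda_{u_{j+1}}$. We have
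\[
\max_\beta h\le h(u_j)+Rd<h(\om_{i_j+K})<h(u_{j+1})-Rd\le\min_{\beta'}h.
\]
Thus $\beta$ and $\beta'$ are disjoint. By the definition of a good time, $\beta$ misses $\om[i_j+K,n]$ and $\beta'$ misses $\om[0,i_{j+1}-K]$.

The first vertex of $\beta$ has height less than $h(u_j)-(K+R)d$, and is therefore the unique lowest vertex of the portion.
Similarly, the last vertex of $\beta'$ is the unique highest. We erase loops separately in $\beta\,\om[i_j,i_j+K]$ and in
$\om[i_{j+1}-K,i_{j+1}]\,\beta'$, and this turns the portion into a bridge. The first and last portions are treated in the same way, with $\beta$ or $\beta'$ absent.
The outcome is a SAW $\om'$ from $v$, in which the $k$ midpoints are renewals.

There is a constant $C_1=C_1(K)$ such that $|\om'|\le n+C_1k$, and such that at most $C_1^k$ choices of $(\om,i_1,\dots,i_k)$ lead to a given $\om'$ with
given midpoints. To see the latter, read $\om'$ from its start. At each midpoint it suffices to specify the lengths of the two adjacent loop-erased walks,
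and the $2K$ original steps that they replaced. These steps determine $u_j$, and hence $\g_{u_j}$.

For each $\om$, choose a set $J(\om)$ of $K$-good times with gaps at least $2K$, such that $|J(\om)|\ge N_K(\om)/(2K)$.
We apply the construction to every subset of $J(\om)$, giving a subset of size $k$ the factor $s^k$, where $0<s\le1$.
With $C_2=1+C_1$ and $C_3=C_1\mu^{C_1}$, this yields
\[
\sum_{\om\in\Si_n(v)}W(\om)(1+s)^{|J(\om)|}\le\sum_{n'\le C_2n}\ \sum_{\om'\in\Si_{n'}(v)}W(\om')(1+C_3s)^{\ren(\om')}.
\]
Let $A=8KC_2C_3/\eps$ and $s=A\eta/C_3$, with $\eta$ small. By Lemma \ref{lem:ren}, the right side is at most $Ce^{2C_2\eta n}$.
The claim follows with $t=(2K)^{-1}\log(1+s)$, since $\eps t\ge\eps s/(4K)=2C_2\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
Let $A_n$ be the set in \eqref{eq:up}, and suppose that $W(A_n)=e^{o(n)}$ along a subsequence. Choose $\om$ uniformly from $A_n$,
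and consider its sequence of height increments, viewed from an independent uniform time. Along a further subsequence, its law converges to
that of a stationary sequence in $\{-d,\dots,d\}^\ZZ$ with mean at least $\eps$. Let $(H_j:j\in\ZZ)$ be the corresponding heights, with $H_0=0$.

By the ergodic theorem, with positive probability $H_j/j$ has a strictly positive limit as $j\to\pm\oo$. There exist therefore $K\ge1$ and $q>0$ such that
\begin{equation}\label{eq:q}
\PP\bigl(H_{-j}<-Rd\text{ and }H_j>Rd\text{ for all }j\ge K\bigr)\ge q.
\end{equation}
By Lemma \ref{lem:good} with $\eps=q/10$, we may fix $t>0$, and then a large $m\ge4K$, such that
\begin{equation}\label{eq:block}
\sum_{\om\in\Si_m(u)}W(\om)e^{tN_K(\om)}\le e^{qtm/5},\qquad u\in V.
\end{equation}

By \eqref{eq:q}, for large $n$ in the subsequence, the mean of $N_K(\om[i,i+m])$ over $\om\in A_n$ and $0\le i\le n-m$ is at least $qm/3$.
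Hence there is a residue class modulo $m$ such that the sum $N(\om)$ of $N_K(\om[i,i+m])$, over those $i$ in the class, has mean at least $qn/4$ on $A_n$.
We now use Jensen's inequality, and then apply \eqref{eq:block} to each block, to obtain
\[
W(A_n)e^{qtn/4}\le\sum_{\om\in\Si_n(v)}W(\om)e^{tN(\om)}\le Ce^{qtn/5}.
\]
Here $C=C(m)$ accounts for the incomplete blocks at the two ends. This contradicts $W(A_n)=e^{o(n)}$.
\end{proof}

\section{Intersections of random bridges}\label{sec:strand}

We assume \eqref{eq:F} in this section and the next, and aim for a contradiction.

The weights form a probability measure on the irreducible bridges from any $u\in O$. The \emph{upward strand} from $u$ is the infinite SAW
obtained by sampling such a bridge, then another from its endpoint, and so on. By \eqref{eq:mtp}, the irreducible bridges ending at $u$ also have total weight $1$.
Sampling their reversals successively gives the \emph{downward strand} from $u$. In either case the sampled walks are called \emph{pieces}.
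Their lengths are independent, with a common law of mean $\ell$ that is the same for the two directions.

For a strand $X$, let $X_i\in O$ be the end of the $i$th piece, so that $h(X_i)$ is strictly monotone in $i$. Let $X[i,j]$ be the part of the strand
from $X_i$ to $X_j$, viewed as a walk or as a set of vertices, and let $X(i,j]=X[i,j]\setminus\{X_i\}$.
\emph{Indices on strands count pieces rather than steps.}

The purpose of this section is to prove the following estimates.

\begin{proposition}\label{prop:hit}
Let $X$, $Y$ be independent strands, with any starting points and any directions.
\begin{enumerate}
\item[(a)] There is a constant $C_0$ such that, for $A\subseteq V$ and integers $T\ge1$,
\[
\PP\bigl(X(T,\oo)\cap A\ne\es\bigr)\le C_0|A|/T.
\]
\item[(b)] For each integer $b\ge1$, uniformly in the starting points,
\[
\PP\bigl(X(T,bT]\cap Y[0,bT]\ne\es\bigr)\to0\qquad\text{as }T\to\oo.
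\]
\end{enumerate}
\end{proposition}

Let $p(u,v)$ be the weight of the set of irreducible bridges from $u$ to $v$. This is an $\sH$-invariant, doubly stochastic matrix on $O$.
It is the transition matrix of $(X_i)$ for an upward strand, and its transpose is that for a downward strand.

\begin{lemma}\label{lem:conn}
There is a connected, locally finite, $\sH$-invariant graph $G'$ on $O$ such that $p(u,v)+p(v,u)\ge c$ for all its edges $\langle u,v\rangle$.
\end{lemma}

\begin{proof}
Let $u,u'\in O$. Follow a long sequence of ascents from some $u^-$ to $u$, then a fixed walk from $u$ to $u'$, and then a long sequence of ascents from $u'$ to some $u^+$.
After loop-erasure this is a bridge from $u^-$ to $u^+$. Thus $u$ and $u'$ are joined by a chain of irreducible bridges, each traversed in one direction or the other.

Choose such a chain for a representative of each of the finitely many orbits of pairs $u,u'\in O$ with $d_G(u,u')\le2R+1$.
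The edges of $G'$ are the images under $\sH$ of the pairs of endpoints of the bridges used.
\end{proof}

In the cubic case, the increments of $\psi(X_i)$ for an upward strand are independent and identically distributed. Let $(S_i)$ be the random walk on $\ZZ^3$ from $0$
with these increments. By \eqref{eq:mtp}, the increments for a downward strand are those of $-S$. The steps of $S$ have a finite first moment by \eqref{eq:F}, and their support generates $\ZZ^3$ by Lemma \ref{lem:conn}.
The homomorphism $\g\mapsto h(\g o)-h(o)$ vanishes on the kernel of $\rho$, since that kernel has finite orbits. Hence $h$ is an affine function of $\psi$ on $O$.
It follows that some linear function of $S_i$ is strictly increasing in $i$, and in particular that $S$ has non-zero drift.

\begin{lemma}\label{lem:green}
Let $g(T)=\sup_{u,v\in O}\sum_{i\ge T}p^i(u,v)$. In the quartic case, $g(T)=o(1/T)$. In the cubic case,
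\begin{equation}\label{eq:S}
g(T)\le\sup_{x\in\ZZ^3}\sum_{i\ge T}\PP(S_i=x)\le\frac CT.
\end{equation}
\end{lemma}

\begin{proof}
By summing over dyadic ranges, it is enough to bound the sums over $T\le i\le2T$, with $T\ge2$.

\emph{Quartic case.} The graph $G'$ is transitive and quasi-isometric to $G$, so its balls have volume at least $cr^4$. Such a graph satisfies the Nash inequality
\[
\|f\|_2^3\le C\|f\|_1\sum_{\langle u,v\rangle\in G'}(f(u)-f(v))^2,\qquad f\in\ell^1(O),
\]
see \cite{CS,SC} and \cite[Sects 5, 14]{Woe}. Let $q=\frac12(1+p)$. Since $p$ is doubly stochastic,
\[
\|f\|_2^2-\|qf\|_2^2\ge\tfrac12\langle(1-p)f,f\rangle=\tfrac14\sum_{u,v}p(u,v)(f(u)-f(v))^2.
\]
Therefore $a_n=\|q^n(\cdot,v)\|_2^2$ satisfies $a_n-a_{n+1}\ge ca_n^{3/2}$, and so $a_n\le Cn^{-2}$. The same holds for the transpose of $q$, whence $q^n(u,v)\le Cn^{-2}$.

The height increments of the $q$-chain are independent and identically distributed, with some mean $\kappa\in(0,\oo)$. Let $\de>0$, and suppose that
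\begin{equation}\label{eq:dev}
|h(v)-h(u)-\kappa n|>\de n.
\end{equation}
Split an $n$-step trajectory from $u$ to $v$ into two halves. On one of them, the height gained differs from its mean by more than $\de n/2$.
The total mass of such halves is $o(1)$ by the weak law of large numbers, where we use \eqref{eq:mtp} for the second half. The other half contributes a factor at most $Cn^{-2}$.
Thus $q^n(u,v)=o(n^{-2})$, uniformly subject to \eqref{eq:dev}. For given $u$, $v$, at most $C\de T+1$ values of $n\in[T,8T]$ violate \eqref{eq:dev}. Since $\de$ is arbitrary,
\[
\sup_{u,v}\sum_{n=T}^{8T}q^n(u,v)=o(1/T).
\]
The $q$-chain is the $p$-chain with independent delays. For $T\le i\le2T$, it makes its $i$th move during $[T,8T]$ with probability at least $\frac12$.
The $p$-chain visits $v$ at most once, and so $\sum_{i=T}^{2T}p^i(u,v)\le2\sum_{n=T}^{8T}q^n(u,v)$.

\emph{Cubic case.} The first inequality of \eqref{eq:S} is immediate. Let $\varphi$ be the characteristic function of $S_1$, and let $\theta=1-1/T$. By Fourier inversion,
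\[
\sum_{i\ge0}\binom{i+2}2\theta^i\,\PP(S_i=x)\le\int_{[-\pi,\pi]^3}\frac{d\xi}{|1-\theta\varphi(\xi)|^3}.
\]
Since the steps generate $\ZZ^3$, we have $1-\mathrm{Re}\,\varphi(\xi)\ge c|\xi|^2$, and hence
\[
|1-\theta\varphi(\xi)|\ge c\bigl(T^{-1}+|\xi|^2+|\mathrm{Im}\,\varphi(\xi)|\bigr).
\]
The function $\varphi$ is continuously differentiable and the drift is non-zero. Therefore one partial derivative of $\mathrm{Im}\,\varphi$, say the first, is bounded away from zero on a small cube about $0$.
On this cube we substitute $y=\mathrm{Im}\,\varphi$ for $\xi_1$, and outside it the integrand is bounded. The integral is thus at most
\[
C+C\int_{\RR^2}\int_\RR\frac{dy\,d\zeta}{(T^{-1}+|\zeta|^2+|y|)^3}\le CT.
\]
The claim follows because $\binom{i+2}2\theta^i\ge cT^2$ for $T\le i\le2T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hit}]
(a) Let $K\ge0$, and set $\eps_K=\EE\bigl[(|\pi|+1)1_{\{|\pi|>K\}}\bigr]$, where $\pi$ is a piece. By \eqref{eq:F}, $\eps_0<\oo$ and $\eps_K\to0$ as $K\to\oo$.
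For $x,y'\in O$, let $F(x,y')$ be the probability that the piece from $x$ has length exceeding $K$ and passes within distance $R$ of $y'$.
Then $\sum_{y'}F(x,y')\le C\eps_K$, and so $\sum_xF(x,y')\le C\eps_K$ by \eqref{eq:mtp}. Every $y\in V$ is within distance $R$ of some $y'\in O$. Therefore,
\begin{equation}\label{eq:long}
\PP\bigl(y\text{ lies in a piece of }X\text{ with index}>T\text{ and length}>K\bigr)\le C\eps_K\,g(T).
\end{equation}
Part (a) follows by Lemma \ref{lem:green}, with $K=0$.

(b) The mean size of $Y[0,bT]$ is at most $1+b\ell T$. In the quartic case, the claim follows from \eqref{eq:long} with $K=0$, since $g(T)=o(1/T)$.

Consider the cubic case, and let $\de\in(0,1)$. By (a), the probability of an intersection in one of the first $\de T$ pieces of $Y$ is at most $C\de+o(1)$.
By (a) and \eqref{eq:long}, the probability of an intersection in a piece of either strand with length exceeding $K$ is at most $Cb\eps_K$.
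Any other intersection gives $i,j\in[\de T,bT]$ with $d_G(X_i,Y_j)\le2K$, and then $\psi(X_i)-\psi(Y_j)$ lies in a finite set depending only on $K$.
Since $\de$ and $K$ are arbitrary, it suffices to prove that, for either choice of sign,
\begin{equation}\label{eq:meet}
\sup_x\PP\bigl(S_i\pm S'_j=x\text{ for some }i,j\in[\de T,bT]\bigr)\to0,
\end{equation}
where $S'$ is an independent copy of $S$. Let $Q=\sum_{i,j\ge0}\PP(S_i=S'_j)$.

Suppose that $Q<\oo$. By the Cauchy--Schwarz inequality, the mean number of solutions $(i,j)$ in \eqref{eq:meet} is at most
$\sum_{i,j\ge\de T}\PP(S_i=S'_j)$, which tends to $0$.

Suppose that $Q=\oo$. The common points of $S$ and $S'$ are ordered by height, and the pair of walks starts afresh at each of them. Their number is therefore
geometric or almost surely infinite, and it is the latter since $Q=\oo$. Hence
\[
\kappa_m:=\PP\bigl(S_k\ne S'_l\text{ for all }1\le k,l\le m\bigr)\to0\qquad\text{as }m\to\oo.
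\]
By \eqref{eq:S}, the probability of a solution with a prescribed value of $i$, or of $j$, is at most $C/(\de T)$.
At a cost of $Cm/(\de T)$, we may thus assume that no solution has an index within $m$ of an end of $[\de T,bT]$.

Take a solution $(i,j)$ with $i$ maximal. Define $S''_l=S'_{j+l}-S'_j$ if the sign in \eqref{eq:meet} is minus, and $S''_l=S'_j-S'_{j-l}$ if it is plus.
In both cases $(S''_l:1\le l\le m)$ has the law of $(S'_l:1\le l\le m)$. By maximality,
\begin{equation}\label{eq:last}
S_{i+k}-S_i\ne S''_l,\qquad1\le k,l\le m.
\end{equation}
For fixed $j$, condition on $S'$. The event \eqref{eq:last} is then independent of $S_i$, with a probability that does not depend on $i$ and has mean $\kappa_m$.
Summing over $i$ by \eqref{eq:S}, and then over $j$, we see that the mean number of solutions satisfying \eqref{eq:last} is at most $Cb\kappa_m/\de$.
We let $T\to\oo$ and then $m\to\oo$ to obtain \eqref{eq:meet}.
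\end{proof}

\section{Proof of Proposition \ref{prop:2}}\label{sec:pf2}

We continue to assume \eqref{eq:F}. Let $L=2\ell$, and fix an integer $M\ge16$ with $4C_0L/M\le1/100$.
Let $T_j=T_0M^j$, where $T_0$ is a large even integer to be chosen below. When $T=T_j$ with $j\ge1$, a set is called \emph{small} if it has at most $2LT/M$ vertices.
By Proposition \ref{prop:hit}(a), for any strand $X$,
\begin{equation}\label{eq:small}
\PP\bigl(X(T/2,\oo)\text{ meets a given small set}\bigr)\le\tfrac1{100}.
\end{equation}

Let $Y$, $Z$ be independent strands with the same starting point and the same direction. For $j\ge0$, let $E_j$ be the event that
\begin{enumerate}
\item[(i)] the walks $Y[0,T_i]$ and $Z[0,T_i]$ have length at most $LT_i$, for $0\le i\le j$,
\item[(ii)] if $j\ge2$, then $Y(T_1,T_j]\cap Z[0,T_j]=\es$ and $Z(T_1,T_j]\cap Y[0,T_j]=\es$.
\end{enumerate}
Thus the strands may intersect only within their first $T_1$ pieces. The events $E_j$ are decreasing, and $E_j$ depends only on the first $T_j$ pieces of each strand.
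We write $s_j$ for its probability when the strands are upward, and $s_j'$ when they are downward.

\begin{lemma}\label{lem:two}
If $T_0$ is large enough, then $s_j\ge\frac12s_{j-1}$ and $s_j\ge2^{-j}$ for $j\ge1$. The same holds for $s'_j$.
\end{lemma}

\begin{proof}
By the law of large numbers, $s_1\ge\frac12\ge\frac12s_0$ for large $T_0$. Let $j\ge1$ and $T=T_j$. On $E_j\setminus E_{j+1}$, one of the following occurs:
the bound in (i) fails for $i=j+1$, or $Y(T_j,T_{j+1}]$ meets $Z[0,T_{j+1}]$, or $Z(T_j,T_{j+1}]$ meets $Y[0,T_{j+1}]$.

Condition on the first $T_{j-1}$ pieces of both strands, and suppose that $E_{j-1}$ holds. These initial parts are small sets, and they are followed by independent strands.
The part $Y(T_j,T_{j+1}]$ uses only pieces of the continuation of $Y$ with index in $(T/2,MT]$, and similarly for $Z$.
By \eqref{eq:small}, Proposition \ref{prop:hit}(b), and the law of large numbers, the three events have total conditional probability at most $\frac2{100}+o(1)$,
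where $o(1)\to0$ as $T_0\to\oo$ uniformly in $j$. For large $T_0$, therefore,
\[
s_{j+1}\ge s_j-\tfrac14s_{j-1},\qquad j\ge1,
\]
and the claim follows by induction. The proof for $s'_j$ is identical.
\end{proof}

We fix such a $T_0$, and integers $a>2dL$ and $b>2adL$. Let $T=T_j$ and $n\in[aT,2aT]$. Let $Y$ consist of the first $n$ pieces of an upward strand from $o$.
Given $Y$, let $Z$ be an upward strand from $Y_0=o$, and let $X$ be an independent downward strand from $Y_n$, each stopped after $2bT$ pieces.
By \eqref{eq:mtp}, an $\sH$-invariant event has the same probability if we start instead from $Y_n=o$ and grow $Y$ downwards. This exchanges the roles of $X$ and $Z$.

\begin{lemma}\label{lem:three}
For all large $j$ and all $n\in[aT,2aT]$, the following hold together with probability at least $\frac18T^{-1/2}$.
\begin{enumerate}
\item[(a)] The walks $X$ and $Z$ are disjoint, and
\[
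Y\cap Z\subseteq Y[0,T_1]\cap Z[0,T_1],\qquad Y\cap X\subseteq Y[n-T_1,n]\cap X[0,T_1].
\]
\item[(b)] The four walks on the right sides above have length at most $LT_1$.
\item[(c)] We have $|Y|\le2aLT$ and $|X|,|Z|\le2bLT$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\le j$, let $E_i$ be the event defined above for the pair $(Y,Z)$, and let $E_i'$ be the corresponding event for the downward pair $(Y^{-1},X)$.
By \eqref{eq:mtp}, the conditional probability of $E'_i$ given $Z$ and $Y[0,n-T_i]$ equals $s'_i$. Since $n\ge2T$, it follows that $\PP(E_i\cap E'_i)=s_is'_i$.
Let $F=E_{j-1}\cap E'_{j-1}$. By Lemma \ref{lem:two}, and since $M\ge16$,
\begin{equation}\label{eq:condF}
\PP(F)\ge4^{-j}\ge T^{-1/2},\qquad\PP(E_j\cap E'_j\mid F)\ge\tfrac14.
\end{equation}

Write $T'=T_{j-1}$. On $F$, the sets $X[0,T']$, $Z[0,T']$, $Y[0,T']$, and $Y[n-T',n]$ are small. Conditionally on $F$, the middle part $Y[T',n-T']$ is an
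unconditioned strand from $Y_{T'}$. The parts of $X$ and $Z$ after their first $T'$ pieces are also unconditioned strands, each given everything else.
We bound the conditional probabilities of the following events using \eqref{eq:small} and Proposition \ref{prop:hit}(b). The terms $o(1)$ tend to $0$ as $j\to\oo$, uniformly in $n$.
\begin{enumerate}
\item[1.] \emph{$Z(T,2bT]$ meets $Y$.} The set $Y$ is the union of two small sets and the middle part, and is independent of the continuation of $Z$. The bound is $\frac2{100}+o(1)$.
\item[2.] \emph{$Y(T,n-T']$ meets $Z[0,T]$.} The latter is the union of a small set and part of an independent strand. The bound is $\frac1{100}+o(1)$.
\item[3.] \emph{One of the two corresponding events occurs for $X$ and $Y^{-1}$.} By symmetry, the bound is $\frac3{100}+o(1)$.
\item[4.] \emph{$X(T,2bT]$ meets $Z$, or $Z(T,2bT]$ meets $X$.} Condition on $Y$ and on the first $T'$ pieces of $X$ and $Z$. The bound is $\frac2{100}+o(1)$.
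\item[5.] \emph{Statement} (c) \emph{fails.} The bound is $o(1)$, by the law of large numbers.
\end{enumerate}
The total is less than $\frac18$ for large $j$. By \eqref{eq:condF}, with probability at least $\frac18T^{-1/2}$, the event $E_j\cap E_j'$ occurs and none of these five events occurs.

In that case (b) and (c) hold. The heights on $Y[0,T]$ and $Z[0,T]$ are at most $h(Y_0)+dLT$, while those on $Y[n-T,n]$ and $X[0,T]$ are at least $h(Y_n)-dLT$.
Since $h(Y_n)-h(Y_0)\ge n>2dLT$, the first two sets are disjoint from the last two. The only intersections not yet excluded are those of $Y[0,T]$ with $Z[0,T]$, and of
$Y[n-T,n]$ with $X[0,T]$. These are restricted by $E_j$ and $E'_j$ as required in (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:2}]
Let $T=T_j$ with $j$ large. For $n\in[aT,2aT]$ and $k,l\in[bT,2bT]$, and for each outcome satisfying (a)--(c) of Lemma \ref{lem:three}, form the walk
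\[
\xi=X[0,k]^{-1}\;Y^{-1}\;Z[0,l].
\]
It climbs from $X_k$ to $Y_n$, descends to $Y_0$, and climbs again to $Z_l$. We mark the two times at which it changes from one strand to the next.
The marked walk determines $k$, $n$, $l$, by the uniqueness of the decomposition into irreducible bridges.

The probability of a given triple $(X[0,k],Y,Z[0,l])$ equals $W(\xi)$. By Lemma \ref{lem:three}, the marked walks so obtained have total weight at least
$cT^3\cdot T^{-1/2}$. By \eqref{eq:mtp}, the same is true of the set of their images under $\sH$ that start at $o$. We work with this set.

By (a), every self-intersection of $\xi$ takes place within one of two \emph{windows}. The top window runs from $X_{T_1}$ through $Y_n$ to $Y_{n-T_1}$,
and the bottom window from $Y_{T_1}$ through $Y_0$ to $Z_{T_1}$. By (b), their lengths are at most $2LT_1$, which does not depend on $j$.
We erase loops in each window, and obtain a SAW $\pi$ with $W(\pi)\ge W(\xi)$.

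By (c), $|\pi|\le CT$ and $h(Y_n)-h(Y_0)\le2adLT<bT$. Each piece changes the height by at least $1$, so that $h(X_k)<h(Y_0)$ and $h(Z_l)>h(Y_n)$. Therefore $\pi$ is a bridge from $o$.

At most $CT$ marked walks lead to a given $\pi$. Indeed, there are at most $CT$ choices for the time at which the erased top window ends.
The remainder of $\pi$ attains its minimum height only inside the erased bottom window, and this locates that window to within a bounded number of steps.
There are then boundedly many choices for the ends of the two windows, for their original contents, and for the marks.

It follows that the bridges from $o$ of length at most $CT$ have total weight at least $cT^{3/2}$. However, such a bridge has at most $CT$ irreducible factors,
and by \eqref{eq:F} the bridges with any given number of factors have total weight $1$. Hence $cT^{3/2}\le CT$, which is false for large $j$. This contradiction shows that \eqref{eq:F} fails.
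\end{proof}

\end{document}
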